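\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}\newcommand{\ord}{\operatorname{ord}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ga}{\mathbb G_a}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}\newcommand{\be}{\mathbf e}
\begin{document}
\title[The digits of $\pi$ and of logarithms]{The digits of $\pi$ and of logarithms:\\ an effective lower bound for the block complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
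\subjclass[2020]{Primary 11A63, 11J82; Secondary 11J87, 68R15}
\keywords{Block complexity, digit changes, zero estimates, interpolation determinants}
\begin{abstract}
Let $p(n)$ be the number of different blocks of $n$ consecutive digits of $\pi$ in an integer base. We prove that the sum of $1/n$ over all $n$ with $p(n)\le fn$ is $O(f^3(\log f)^2)$. Hence, for every $\eta<1/3$,
\[
p(n)\ \ge\ n(\log n)^{\eta}
\]
outside a set of logarithmic density zero. The previous bound was $\limsup p(n)/n\ge2$. We also show that the first $N$ digits contain $\gg(\log N)^{3/2}/\log\log N$ digit changes. The constants are effective, and both results hold for nonzero logarithms and arctangents of rational numbers. The main tool is a zero estimate on $\Gm^2\times\Ga^m$ in which consecutive weights need only differ by a factor polynomial in $m$. As a complement, we prove that the distance from $\operatorname{lcm}(1,\dots,n)\,\pi$ to the nearest integer is $e^{-o(n)}$.
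\end{abstract}
\maketitle

\noindent\textit{Sources.}
Interpolation determinants with separated weights were introduced by OpenAI \cite{OAI} for $\pi$, and were applied to logarithms in \cite{LJZ,C1}. Charts with several torus coordinates, and the general form of the curve inequality for them, are due to Chudnovsky \cite{C1,C2}. The extraction of powers of the base from such a determinant is due to Yu \cite{Y1,Y2}. The passage from digits to Diophantine inequalities follows \cite{AB,BE}. Section~\ref{sec:new} lists the new ingredients.

\section{Results}

\subsection{The theorems}
Fix an integer $b\ge2$. Let $\xi$ be one of the numbers
\[
\pi,\qquad \log r\quad(r\in\Q,\ r>0,\ r\ne1),\qquad \arctan r\quad(r\in\Q,\ r\ne0),
\]
and write $\xi=\lfloor\xi\rfloor+\sum_{k\ge1}\xi_kb^{-k}$ with digits $0\le\xi_k<b$. The \emph{block complexity} $p(n)$ is the number of different words $\xi_{s+1}\cdots\xi_{s+n}$, $s\ge0$. We write $\ch(N)$ for the number of $k\le N$ with $\xi_k\ne\xi_{k+1}$.

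\begin{theorem}\label{main}
There is an effective constant $C=C(\xi,b)$ such that for every real $f\ge2$
\begin{equation}\label{eq:main}
\sum_{\substack{n\ge1\\ p(n)\le fn}}\frac1n\ \le\ Cf^3(\log f)^2 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For every $\eta<1/3$, the set of $n$ with $p(n)<n(\log n)^\eta$ has logarithmic density zero. There are effective constants $c>0$ and $N_0$ such that every interval $[\sqrt N,N]$, $N\ge N_0$, contains an integer $n$ with
\[
p(n)\ \ge\ c\,n\,\frac{(\log N)^{1/3}}{(\log\log N)^{2/3}} .
\]
\end{corollary}

\begin{theorem}\label{changes}
There are effective constants $c>0$ and $N_0$ such that
\[
\ch(N)\ \ge\ c\,\frac{(\log N)^{3/2}}{\log\log N}\qquad(N\ge N_0).
\]
\end{theorem}

In particular, this is a lower bound both for the number of zeros and for the number of ones among the first $N$ binary digits of $\pi$, after a change of $c$.

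The last result is independent of the others. In it the powers of $b$ are replaced by denominators with an unbounded number of prime factors. Let $\|\cdot\|$ be the distance to the nearest integer, and put $L_n=\operatorname{lcm}(1,\dots,n)$.

\begin{theorem}\label{lcm}
For every $\eps>0$ we have $\|L_n\pi\|>e^{-\eps n}$ for all sufficiently large $n$.
\end{theorem}

\subsection{Context}
It is expected that $p(n)=b^n$ for all these numbers. That remains open. Irrationality alone gives $p(n)\ge n+1$.

For algebraic irrational numbers, Adamczewski and Bugeaud \cite{AB} proved that $p(n)/n\to\infty$. Bugeaud and Evertse \cite{BE} proved that $p(n)/(n(\log n)^\eta)$ is unbounded for $\eta<1/11$, and that $\ch(N)\gg(\log N)^{3/2}(\log\log N)^{-1/2}$. Stephan \cite{St} has raised $1/11$ to $1/2$. These proofs use the Subspace Theorem, which requires algebraic coefficients, so they do not apply to $\pi$ or $\log2$.

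The irrationality exponents of $\pi$ and $\log r$ are now known to equal $2$ \cite{OAI,LJZ}. This property cannot imply more than a linear lower bound for $p(n)$, since $\sum_k2^{-2^k}$ has exponent $2$ and linear complexity. Yu \cite{Y1,Y2} established Ridout's theorem for $\pi$ and deduced
\[
\limsup_{n\to\infty}\frac{p(n)}n\ge2,\qquad \frac{\ch(N)}{\log N}\to\infty ,
\]
the second with no rate. These are the strongest bounds for $\pi$ that we have found in the literature. Theorems~\ref{main} and~\ref{changes} improve each of them by a power of the logarithm. In the situation of Theorem~\ref{lcm}, the results of \cite{OAI,Y2} give only $\|L_n\pi\|>e^{-(1+\eps)n}$, because a fixed set of primes contributes $e^{o(n)}$ to $L_n$.

\subsection{Plan of the proof}
Call a pair of integers $0\le s<t$ \emph{$\eps$-good} if
\begin{equation}\label{good}
t-s\ge\eps t\qquad\text{and}\qquad\|(b^t-b^s)\xi\|\le b^{-\eps t}.
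\end{equation}
A repeated block of digits produces a good pair. Theorems~\ref{main} and~\ref{changes} are deduced in Section~\ref{sec:red} from the following bound for chains of good pairs.

\begin{theorem}[Chains]\label{chain}
There is an effective constant $C_1=C_1(\xi,b)$ with the following property. Let $0<\eps\le1/4$, let $m\ge10$ be an integer with $m\eps^2\ge C_1\log m$, and put $R=4(m+2)^6$. Then there are no $\eps$-good pairs $(s_i,t_i)$, $1\le i\le2m$, such that $t_{i+1}\ge Rt_i$ for all $i$ and all the ratios $s_i/t_i$ lie in one interval of length $\eps/4$.
\end{theorem}

Sections~\ref{sec:zero}--\ref{sec:nef} prove a zero estimate. It attaches a nonzero determinant to a hypothetical chain. This determinant is bounded below in Section~\ref{sec:ar} and above in Section~\ref{sec:an}, and the two bounds are compared in Section~\ref{sec:end}. Theorem~\ref{lcm} is proved in Section~\ref{sec:lcm}.

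\subsection{What is new}\label{sec:new}
\begin{enumerate}[leftmargin=2em]
\item \emph{Polynomial separation.} The separation condition of \cite{C2} requires, among other things, that consecutive weights differ by a factor larger than $m^m$. Here a factor $O(m^6)$ is enough. We compare two extreme bases of the space of relative differentials, and the gain from this comparison grows with the codimension (Step~5 of Section~\ref{sec:curve}). Evertse \cite{E} made the analogous improvement of Roth's lemma.
\item \emph{Three planes.} The determinant is treated as a polynomial in the three integers attached to each good pair. It vanishes to about one third of its degree along each of two planes, and almost vanishes to that order along a third. The errors are uniform in $m$.
\item \emph{Denominators of the logarithm.} In Theorem~\ref{lcm} these are not made negligible. They coincide with the denominators of the approximations, and half of their cost is recovered from Cauchy's inequality on a large circle.
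\end{enumerate}

\subsection{Conventions}
Put $\iota=1$ if $\xi=\log r$, and $\iota=2\sqrt{-1}$ otherwise. In every case
\[
\alpha:=e^{\iota\xi}\in\Q(\sqrt{-1})^\times .
\]
Implied constants are effective and depend only on $\xi$ and $b$. Multi-indices have nonnegative integer entries. For a multi-index $a$ we write $|a|=\sum a_i$ and $w\cdot a=\sum w_ia_i$.

\section{Reduction to chains of good pairs}\label{sec:red}

\begin{lemma}\label{pair}
Suppose that $0\le s<t'$ and $\xi_{s+1}\cdots\xi_{s+n}=\xi_{t'+1}\cdots\xi_{t'+n}$. Then there is an integer $t$ with
\[
t'\le t\le t'+n/4,\qquad t-s\ge n/4,\qquad\|(b^t-b^s)\xi\|\le b^{-n/2}.
\]
\end{lemma}
\begin{proof}
The hypothesis gives $\|(b^{t'}-b^s)\xi\|\le b^{-n}$. If $t'-s\ge n/4$, take $t=t'$. Otherwise let $t-s$ be the least multiple of $t'-s$ that is at least $n/4$. Then $t<t'+n/4$ and $t-s<n/2$. The quotient $(b^t-b^s)/(b^{t'}-b^s)$ is an integer, and it is at most $b^{t-s}\le b^{n/2}$.
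\end{proof}

In the rest of this section we assume Theorem~\ref{chain}.

\begin{lemma}\label{cover}
Let $0<\eps\le1/4$ and let $I$ be an interval of length $\eps/4$. The integers $t$ that occur in an $\eps$-good pair with $s/t\in I$ lie in $O(\eps^{-2}\log(1/\eps))$ intervals of the form $[T,RT]$, where $\log R=O(\log(1/\eps))$.
\end{lemma}
\begin{proof}
Take the least $m$ allowed in Theorem~\ref{chain}. Let $t_1$ be the least of the integers in question, and let $t_{i+1}$ be the least one that is at least $Rt_i$. This sequence has fewer than $2m$ terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\eps=1/(8f)$ and suppose that $p(n)\le fn$. Two of the blocks of length $n$ at the positions $0,1,\dots,p(n)$ agree. Lemma~\ref{pair} gives a pair $(s,t)$ with $n/4\le t\le2fn$. It is $\eps$-good, since $\eps t\le n/4$.

Cover $[0,1]$ by $O(f)$ intervals of length $\eps/4$ and apply Lemma~\ref{cover} to each. It follows that all such $n$ lie in $O(f^3\log f)$ intervals $[T/(2f),4RT]$. On each of these the sum of $1/n$ is at most $1+\log(8fR)=O(\log f)$.
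\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the first assertion we may assume $\eta>0$. With $f=(\log N)^\eta$ the right side of \eqref{eq:main} is $o(\log N)$. For the second take $f=c(\log N)^{1/3}(\log\log N)^{-2/3}$. If $c$ is small and $N$ is large, the right side of \eqref{eq:main} is at most $\frac14\log N$. This is less than the sum of $1/n$ over $[\sqrt N,N]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{changes}]
Let $0<\eps\le1/4$. Call an integer $s\ge1/\eps$ \emph{quiet} if $\xi_k=\xi_{k+1}$ for all $k$ with $s<k\le(1+9\eps)s$. For such $s$, Lemma~\ref{pair} applies with $t'=s+1$ and $n=\lfloor9\eps s\rfloor\ge8\eps s$. It gives $t\le(1+4\eps)s\le2s$. So $(s,t)$ is $\eps$-good and $s/t\in[1-4\eps,1]$. Sixteen applications of Lemma~\ref{cover} show that the sum of $1/s$ over the quiet $s$ is $O(\eps^{-2}\log^2(1/\eps))$.

Every other $s\in[1/\eps,N/4]$ lies in an interval $[k/(1+9\eps),k)$ with $k\le N$ and $\xi_k\ne\xi_{k+1}$. For one value of $k$, the sum of $1/s$ over these $s$ is at most $\eps+\log(1+9\eps)\le10\eps$. Hence
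\[
10\,\eps\ch(N)\ \ge\ \log(\eps N)-O\big(\eps^{-2}\log^2(1/\eps)\big).
\]
Take $\eps=C_2\log\log N/\sqrt{\log N}$ with a large constant $C_2$. For large $N$ the right side is at least $\frac12\log N$.
\end{proof}

\section{The zero estimate}\label{sec:zero}

Let $m,K,\omega,v,w_1,\dots,w_m$ be positive integers and let $\theta\in[\frac12,1)$ be rational. Put
\[
\ell=m+2,\qquad\Gamma=2\ell^3 .
\]
The space $\mathbb A^\ell$ has two \emph{torus} coordinates $Y_1,Y_2$ and $m$ \emph{additive} coordinates $X_1,\dots,X_m$. We index two systems of weights by these coordinates:
\[
W=(\omega,\omega,w_1,\dots,w_m),\qquad V=(v,v,w_1/\theta,\dots,w_m/\theta).
\]
Let $\alpha,c_1,\dots,c_m$ be nonzero complex numbers. Let $(y_i,z_i)\in\Z^2$, $1\le i\le m$, be nonzero and pairwise non-proportional. The \emph{centers} are the $K$ distinct points $(\alpha^J,\alpha^J,Jc_1,\dots,Jc_m)$, $0\le J<K$. At the center of index $J$ we use the local coordinates $\tau_1,\tau_2,u_1,\dots,u_m$ defined by
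\begin{equation}\label{chart}
Y_j=\alpha^J(1+\tau_j),\qquad X_i=Jc_i+u_i+y_i\log(1+\tau_1)+z_i\log(1+\tau_2).
\end{equation}
The $W$-degree of $Y^hX^\gamma$ is $\omega|h|+w\cdot\gamma$. The \emph{order} of a polynomial at a center is the least value of $v|\lambda|+w\cdot\beta/\theta$ over the monomials $\tau^\lambda u^\beta$ of its expansion.

\begin{theorem}[Zero estimate]\label{zero}
Assume that
\begin{equation}\label{sep}
\omega\ge\Gamma^3v,\qquad w_1>\Gamma^\ell v,\qquad w_{i+1}\ge\Gamma^2w_i\quad(1\le i<m).
\end{equation}
Let $H>0$. If there is a nonzero polynomial $P$ of $W$-degree at most $H$ with order at least $H$ at every center, then
\[
K(\omega/v)^2\theta^m\le4 .
\]
\end{theorem}

In the next two sections we fix such a polynomial $P$.

\section{The curve inequality}\label{sec:curve}

Let $\mathcal C\subset\mathbb A^\ell$ be an irreducible curve through at least one center. Let $\mathfrak p$ run over the places of its function field, and let $x$ run over the $\ell$ coordinates. Put
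\[
\deg_W\mathcal C=\sum_{\mathfrak p}\max\Big(0,\ \max_x\frac{-\ord_{\mathfrak p}x}{W_x}\Big).
\]
If $\mathfrak p$ lies over a center, use the coordinates \eqref{chart} there and put
\[
h_{\mathfrak p}=\min\Big(\min_j\frac{\ord_{\mathfrak p}\tau_j}{v},\ \min_i\frac{\ord_{\mathfrak p}u_i}{w_i/\theta}\Big).
\]
At all other places put $h_{\mathfrak p}=0$. A rational function on a curve has as many zeros as poles. So if a polynomial of $W$-degree at most $H_1$ does not vanish identically on $\mathcal C$, and has order at least $H_2$ at every center on $\mathcal C$, then
\begin{equation}\label{zp}
H_2\sum_{\mathfrak p}h_{\mathfrak p}\le H_1\deg_W\mathcal C .
\end{equation}

\begin{proposition}\label{CI}
Under the hypotheses of Theorem~\ref{zero},
$(1-1/\ell)\sum_{\mathfrak p}h_{\mathfrak p}\le\deg_W\mathcal C$.
\end{proposition}

Steps 1--3 below are the product theorem argument of Faltings \cite{Fa}, in the weighted form of \cite{OAI,C1,C2}. The residue argument in Step~4 is also used in \cite{C1,C2}.

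\begin{proof}
\emph{Step 1: derivatives.} Consider the commuting derivations
\[
D_{Y_1}=Y_1\partial_{Y_1}+\sum_iy_i\partial_{X_i},\qquad D_{Y_2}=Y_2\partial_{Y_2}+\sum_iz_i\partial_{X_i},\qquad D_{X_i}=\partial_{X_i}.
\]
Where $Y_1Y_2\ne0$ they are dual to the forms
\begin{equation}\label{coframe}
\frac{dY_1}{Y_1},\qquad\frac{dY_2}{Y_2},\qquad\eta_i=dX_i-y_i\frac{dY_1}{Y_1}-z_i\frac{dY_2}{Y_2}.
\end{equation}
They do not raise the $W$-degree. In the coordinates \eqref{chart} they are $(1+\tau_j)\partial_{\tau_j}$ and $\partial_{u_i}$. Hence $D^\mu=\prod_xD_x^{\mu_x}$ lowers the order at a center by at most $V\cdot\mu$.

For $0\le k\le\ell$ let $I_k$ be the ideal generated by the $D^\mu P$ with $V\cdot\mu\le kH/\ell^2$. The generators of $I_\ell$ have order at least $(1-1/\ell)H$ at every center. If one of them does not vanish on $\mathcal C$, then \eqref{zp} gives the result. So we may assume that $\mathcal C$ lies in the zero set of every $I_k$.

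\emph{Step 2: a persistent component.} Take the largest dimension of a component of the zero set of $I_k$ that contains $\mathcal C$. It lies between $1$ and $\ell-1$ and does not increase with $k$, so it is the same for some $k$ and $k+1$. The two zero sets then have a common irreducible component $Z\supset\mathcal C$. Let $d\ge1$ be its codimension. By Leibniz's rule,
\begin{equation}\label{persist}
D^\mu G\ \text{vanishes on }Z\qquad\text{whenever }G\in I_k\text{ and }V\cdot\mu\le H/\ell^2 .
\end{equation}
Since $Z$ contains a center, $Y_1Y_2$ is not identically zero on $Z$. Let $\Omega$ be the space of differentials of $\C(Z)$ over $\C$. It has dimension $\ell-d$ over $\C(Z)$.

\emph{Step 3: comparison of weights.} Let $S$ be a set of coordinates whose differentials form a basis of $\Omega$. Let $S'$ be a set of coordinates for which the corresponding forms \eqref{coframe} are a basis of $\Omega$. We claim that
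\begin{equation}\label{cmp}
\prod_{x\notin S}W_x\le\ell^{3d}\prod_{x\notin S'}V_x .
\end{equation}
Let $\Lambda$ be the length of $\mathcal O_{\mathbb A^\ell,Z}/I_k$.

For an upper bound, let $\mathbb F$ be the field of rational functions in the coordinates of $S$. Then $Z$ gives an isolated point of the scheme defined by $I_k$ in $\mathbb A^d_{\mathbb F}$, and the local ring at this point has $\mathbb F$-dimension at least $\Lambda$. Substitute $x=\tilde x^{W_x}$ for each $x\notin S$. This is a finite flat map of degree $\prod_{x\notin S}W_x$, and it turns the generators of $I_k$ into polynomials of ordinary degree at most $H$. B\'ezout's inequality for isolated zeros gives $\Lambda\prod_{x\notin S}W_x\le H^d$.

For a lower bound, take a general point of $Z$. Near it, $\mathcal O/I_k$ has a filtration with $\Lambda$ quotients, each isomorphic to $\mathcal O_Z$. The flows of the $D_x$, $x\notin S'$, sweep out a germ $\Sigma$ of dimension $d$ through this point, and $\Sigma$ is transversal to $Z$. Hence $\dim_\C\mathcal O_\Sigma/I_k\mathcal O_\Sigma\le\Lambda$. In the flow coordinates on $\Sigma$, \eqref{persist} says that the elements of $I_k\mathcal O_\Sigma$ contain no monomial of $V$-weight at most $H/\ell^2$. The number of such monomials is at least the volume of the corresponding simplex. Thus
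\[
\Lambda\ge\frac{(H/\ell^2)^d}{d!\prod_{x\notin S'}V_x}.
\]
Since $d!\le\ell^d$, the two bounds give \eqref{cmp}.

\emph{Step 4: relative differentials that vanish.} Let $\Omega_0\subset\Omega$ be the span of $dY_1$ and $dY_2$, and put $e=\dim\Omega_0\in\{0,1,2\}$. Choose a set $S_0$ of $e$ torus coordinates whose differentials form a basis of $\Omega_0$. The forms $dX_i$ and $\eta_i$ have the same image $\bar\eta_i$ in $\Omega/\Omega_0$, and these images span the quotient. If $r$ is its dimension, then
\[
d=(2-e)+(m-r).
\]
Call $E\subset\{1,\dots,m\}$ a \emph{basis} if the $\bar\eta_i$, $i\in E$, form a basis of $\Omega/\Omega_0$. For two bases $E,E'$, apply \eqref{cmp} to $S=S_0\cup\{X_i:i\in E\}$ and $S'=S_0\cup\{X_i:i\in E'\}$. Since $\theta\ge\frac12$, we get
\begin{equation}\label{two}
\Big(\frac\omega v\Big)^{2-e}\ \frac{\prod_{i\in E'}w_i}{\prod_{i\in E}w_i}\ \le\ \Gamma^d .
\end{equation}

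Let $l$ be the number of indices $i$ with $\bar\eta_i=0$, and consider one of them. Then $\eta_i\in\Omega_0$. If $\eta_i\ne0$, we may take $E'=E$ and replace a suitable torus coordinate in $S'$ by $X_i$. Then \eqref{cmp} gives $(\omega/v)^{2-e}w_i/v\le\Gamma^d$, contrary to \eqref{sep}. So $\eta_i=0$ in $\Omega$, that is,
\[
dX_i=\frac{d\chi_i}{\chi_i}\quad\text{on }Z,\qquad\chi_i=Y_1^{y_i}Y_2^{z_i}.
\]
If $\chi_i$ were nonconstant, restrict to a general curve in $Z$ on which it is nonconstant. On the complete smooth model of this curve the right side would have a nonzero residue, while the left side has none. Therefore $\chi_i$ and $X_i$ are both constant on $Z$. The pairs $(y_i,z_i)$ are nonzero and pairwise non-proportional, so
\begin{equation}\label{loops}
l=0\ \text{ if }e=2,\qquad l\le1\ \text{ if }e=1 .
\end{equation}

\emph{Step 5: the two extreme bases.} Let $E$ be the basis chosen greedily in the order $1,\dots,m$, and let $E'$ be the basis chosen greedily in the order $m,\dots,1$. For $1\le j<m$ let $U_j^-$ be the span of the $\bar\eta_i$ with $i\le j$, and let $U_j^+$ be the span of those with $i>j$. The number of elements greater than $j$ is $\dim U_j^+$ in $E'$, and $r-\dim U_j^-$ in $E$. The difference of these numbers is $g_j=\dim(U_j^-\cap U_j^+)$. Hence
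\[
\frac{\prod_{i\in E'}w_i}{\prod_{i\in E}w_i}=\prod_{j=1}^{m-1}\Big(\frac{w_{j+1}}{w_j}\Big)^{g_j}.
\]
If $i\notin E$ and $\bar\eta_i\ne0$, then $i\ge2$ and $\bar\eta_i\in U_{i-1}^-\cap U_{i-1}^+$, so $g_{i-1}\ge1$. There are $m-r-l$ such indices. Now \eqref{sep} and \eqref{two} give $3(2-e)+2(m-r-l)\le d$, that is,
\begin{equation}\label{final}
2(2-e)+(m-r-l)\le l .
\end{equation}

\emph{Step 6: conclusion.} If $e=2$, then \eqref{loops} and \eqref{final} give $r=m$ and $d=0$, which is false. If $e=1$, they give $2\le l\le1$. So $e=0$ and $l>0$. Thus $Y_1$, $Y_2$ and some $X_i$ are constant on $\mathcal C$. Since $c_i\ne0$, the curve contains only one center, say that of index $J$. On the branches through it, $\tau_1=\tau_2=0$.

Choose an additive coordinate $X_j$ that is nonconstant on $\mathcal C$. On those branches $u_j=X_j-Jc_j$. Counting the zeros and poles of this function gives $(w_j/\theta)\sum h_{\mathfrak p}\le w_j\deg_W\mathcal C$. As $\theta<1$, the proposition follows.
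\end{proof}

\section{From the curve inequality to the zero estimate}\label{sec:nef}

Let $Q$ be a positive integer such that all $Q/W_x$ and $Q/V_x$ are integers. Compactify $\mathbb A^\ell$ by the weighted projective space $\mathbb P(1,\omega,\omega,w_1,\dots,w_m)$. The ample invertible sheaf $\mathcal L=\mathcal O(Q)$ is generated by $1$ and the powers $x^{Q/W_x}$. So $\mathcal L^\ell=Q^\ell/\prod W_x$, and the degree of $\mathcal L$ on the closure of $\mathcal C$ is $Q\deg_W\mathcal C$.

At each center, the elements $\tau_j^{Q/v}$ and $u_i^{Q\theta/w_i}$ generate an ideal of finite colength in the completed local ring. Its multiplicity is $Q^\ell/\prod V_x$. These ideals come from an ideal sheaf that is trivial away from the centers. Blow it up, and let $\mathcal E$ be the exceptional Cartier divisor. The degree of $\mathcal E$ on the strict transform of $\mathcal C$ is $Q\sum h_{\mathfrak p}$.

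The class $\mathcal L-(1-1/\ell)\mathcal E$ is nef. Indeed, on a contracted curve its degree is positive because $-\mathcal E$ is relatively ample. On a curve whose image avoids the centers it has the degree of $\mathcal L$. For all remaining curves Proposition~\ref{CI} applies. By Kleiman's theorem \cite[Theorem~1.4.9]{La}, a nef class has nonnegative top self-intersection. Moreover $-(-\mathcal E)^\ell$ is the sum of the multiplicities \cite[\S4.3]{Fu}. Therefore
\[
\frac{Q^\ell}{\prod W_x}\ \ge\ \Big(1-\frac1\ell\Big)^{\ell}\frac{KQ^\ell}{\prod V_x}.
\]
Since $(1-1/\ell)^\ell\ge\frac14$, this proves Theorem~\ref{zero}. \qed

\section{The determinant and its lower bound}\label{sec:ar}

\subsection{The setting}
Suppose that there is a chain as in Theorem~\ref{chain}, with $C_1$ large. Discard its first $m$ pairs and number the others from $1$ to $m$. Put
\[
w_i=t_i,\qquad y_i=b^{t_i},\qquad z_i=-b^{s_i},\qquad\kappa=\min_i\frac{s_i}{t_i},\qquad\kappa'=\max_i\frac{s_i}{t_i}.
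\]
Let $x_i$ be the integer nearest to $(y_i+z_i)\xi$, and put $c_i=\iota x_i$. We have $w_1\ge R^m$ and $m\ge C_1$, so $x_i\ne0$. Since $\eps R>1$, the first condition in \eqref{good} shows that the differences $t_i-s_i$ increase strictly. Hence the pairs $(y_i,z_i)$ are pairwise non-proportional.

Choose a rational $\delta\in[\eps/40,\eps/20]$ and put
\begin{equation}\label{par}
\begin{gathered}
\theta=(1-\delta)^3,\qquad A=(1-\delta)^2m^{-9/m},\\
K=\lceil m(1-\delta)^{-m}\rceil,\qquad\omega=mK,\qquad v=m^2 .
\end{gathered}
\end{equation}
The conditions \eqref{sep} hold. Indeed, $R=\Gamma^2$ and $w_1\ge\Gamma^{2m}>\Gamma^\ell v$, and
\[
\omega/v\ge e^{\delta m}\ge m^{C_1/40}\ge m^{12}\ge\Gamma^3
\]
if $C_1\ge480$. We also have
\begin{equation}\label{vol}
K(\omega/v)^2\theta^m\ge m>4,\qquad\frac K\omega=\frac1m,\qquad\frac{\log K}{w_1}=O\Big(\frac1m\Big).
\end{equation}
From now on $H$ is an integer that is large in terms of all these data.

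\subsection{The matrix}
Let $G_i$ be the Taylor polynomial of $\log(1+\tau)$ of degree $T_i=\lceil w_i/m\rceil$. The \emph{columns} are the monomials $Y^hX^\gamma$ of $W$-degree at most $H$; let $M$ be their number. The \emph{rows} are the triples $(J,\lambda,\beta)$ with $0\le J<K$ and $v|\lambda|+w\cdot\beta/\theta<H$. With indeterminates $\bx_i,\by_i,\bz_i$, the entries are
\begin{equation}\label{entry}
[\tau^\lambda u^\beta]\ \alpha^{J|h|}(1+\tau_1)^{h_1}(1+\tau_2)^{h_2}\prod_i\big(u_i+J\iota\bx_i+\by_iG_i(\tau_1)+\bz_iG_i(\tau_2)\big)^{\gamma_i}.
\end{equation}

\begin{lemma}
At $(\bx,\by,\bz)=(x,y,z)$ this matrix has rank $M$.
\end{lemma}
\begin{proof}
Replacing the logarithms in \eqref{chart} by $G_i$ amounts to adding to $u_i$ a series in $\tau$ of order greater than $vT_i\ge w_i/\theta$. This substitution preserves orders. So a nonzero vector in the kernel would be a polynomial of $W$-degree at most $H$ and of order at least $H$ at every center. By \eqref{vol} this contradicts Theorem~\ref{zero}.
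\end{proof}

Select $M$ rows that are independent at $(x,y,z)$, and let $\Delta(\bx,\by,\bz)$ be their determinant. Thus $\Delta(x,y,z)\ne0$. With sums over the selected rows, put
\[
B=\frac1{MH}\sum_{\rm rows}w\cdot\beta\in[0,\theta],\qquad N_i=\sum_{\rm columns}\gamma_i-\sum_{\rm rows}\beta_i,\qquad g=\Big(1-\frac1m\Big)A-B .
\]
A nonzero entry \eqref{entry} is homogeneous of degree $\gamma_i-\beta_i\ge0$ in $(\bx_i,\by_i,\bz_i)$. Hence $\Delta$ is homogeneous of degree $N_i\ge0$ in these variables, and
\begin{equation}\label{deg}
\sum_iw_iN_i\le(1-B)MH .
\end{equation}

\subsection{Counting}
Let $\mathcal A$ be the set of multi-indices $a$ with $w\cdot a\le AH$. As $H\to\infty$,
\[
M\sim\frac{H^{m+2}}{(m+2)!\,\omega^2\prod w_i},\qquad|\mathcal A|\sim\frac{(AH)^m}{m!\prod w_i}.
\]
By \eqref{par}, $\omega^2A^m\le4m^{-5}$. Since $16(m+1)(m+2)<m^4$, for large $H$ we have
\begin{equation}\label{count}
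4H^2|\mathcal A|\le M/m .
\end{equation}

\subsection{The lower bound}
The next lemma is Yu's expansion argument \cite{Y1}, applied to each torus direction separately.

\begin{lemma}\label{mono}
Every monomial $\bx^k\by^{k'}\bz^{k''}$ of $\Delta$ satisfies $w\cdot k'\ge gMH$ and $w\cdot k''\ge gMH$.
\end{lemma}
\begin{proof}
The two cases are symmetric, so we treat $\bz$. Put $U_i=J\iota\bx_i+\by_iG_i(\tau_1)$. By Taylor's formula,
\[
[u^\beta]\prod_i\big(u_i+U_i+\bz_iG_i(\tau_2)\big)^{\gamma_i}
=\sum_{a\ge\beta}\binom a\beta\prod_i\big(\bz_iG_i(\tau_2)\big)^{a_i-\beta_i}\cdot\binom\gamma aU^{\gamma-a}.
\]
So the row $(J,\lambda,\beta)$ is a finite linear combination, with coefficients in $\Q\,\bz^{a-\beta}$, of the vectors
\[
\mathbf v(J,\lambda_1,j,a)=\Big(\alpha^{J|h|}\binom{h_2}{j}\binom\gamma a\,[\tau_1^{\lambda_1}]\,(1+\tau_1)^{h_1}U^{\gamma-a}\Big)_{h,\gamma}.
\]
These vectors do not involve $\bz$, and they vanish for $j>H/\omega$. The number of nonzero ones with $a\in\mathcal A$ is at most $K(H/v+1)(H/\omega+1)|\mathcal A|\le H^2|\mathcal A|$. By \eqref{count} this is at most $M/m$.

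Expand $\Delta$ by linearity in the rows. A nonzero term uses $M$ different vectors, so at least $(1-1/m)M$ of them have $w\cdot a>AH$. Its weight in $\bz$ is therefore $\sum_{\rm rows}w\cdot(a-\beta)\ge gMH$.
\end{proof}

\begin{proposition}\label{lower}
$\displaystyle\frac{\log_b|\Delta(x,y,z)|}{MH}\ \ge\ (1+\kappa)g-O\Big(\frac1m\Big)$.
\end{proposition}
\begin{proof}
Let $q$ be the least positive integer with $q\alpha\in\Z[\sqrt{-1}]$, and put
$\mathcal D=q^{MK\lfloor H/\omega\rfloor}\prod_iL_{T_i}^{N_i}$.
The polynomials $L_{T_i}G_i$ have integer coefficients, so the coefficients of $\mathcal D\Delta$ are Gaussian integers. Chebyshev's bound $\log L_T=O(T)$, together with \eqref{vol} and \eqref{deg}, gives $\log\mathcal D=O(MH/m)$.

At $(x,y,z)$, a monomial of $\Delta$ is an integer divisible by $b^{t\cdot k'+s\cdot k''}$. By Lemma~\ref{mono} this exponent is at least $(1+\kappa)gMH$. So the nonzero Gaussian integer $\mathcal D\Delta(x,y,z)$ has modulus at least $b^{(1+\kappa)gMH}$.
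\end{proof}

\section{The upper bound}\label{sec:an}

\begin{lemma}\label{had}
Consider $M$ linear forms on the Hermitian space $\C^M$, each of norm at most $U$. Suppose that on a subspace of codimension at most $M/m$ each has norm at most $\vartheta U$, where $0<\vartheta\le1$. Then their determinant has modulus at most $(\sqrt M\,U)^M\vartheta^{(1-1/m)M}$.
\end{lemma}
\begin{proof}
Extend an orthonormal basis of the subspace to one of $\C^M$, and apply Hadamard's inequality to the columns.
\end{proof}

Put $\Delta^*(\be,\by,\bz)=\Delta(\xi(\by+\bz)+\be,\by,\bz)$ and $r_i=b^{-(1+\eps)w_i}$.

\begin{lemma}\label{disc}
For all complex $\be,\by,\bz$ with $|\be_i|\le r_i$, $|\by_i|\le1$ and $|\bz_i|\le1$,
\[
|\Delta^*(\be,\by,\bz)|\le b^{-(1+\eps)gMH+O(MH/m)} .
\]
\end{lemma}
\begin{proof}
Let $P$ be a linear combination of the column monomials whose coefficient vector has norm $1$. Define
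\[
F(\zeta,u)=P\big(e^{\zeta_1},e^{\zeta_2},(\by_i\zeta_1+\bz_i\zeta_2+u_i)_i\big)=\sum_{k,a}F_{k,a}\zeta^ku^a .
\]
Only indices $a$ with $w\cdot a\le H$ occur. Put $\varrho=K|\iota\xi|+1$. For $|\zeta_j|\le b\varrho$ and $|u_i|\le1$, \eqref{vol} gives
\[
|F|\le\sqrt M\,e^{b\varrho H/\omega}(2b\varrho+1)^{H/w_1}=b^{O(H/m)}.
\]
Here and below, factors polynomial in $H$ are absorbed because $H$ is large. By Cauchy's inequality, $|F_{k,a}|\le b^{O(H/m)}(b\varrho)^{-|k|}$.

Since $e^{\iota\xi}=\alpha$, the value of the row $(J,\lambda,\beta)$ at $P$ is $[\tau^\lambda u^\beta]\,F(\zeta(\tau),u+\psi(\tau))$, where
\begin{align*}
\zeta_j(\tau)&=J\iota\xi+\log(1+\tau_j),\\
\psi_i(\tau)&=J\iota\be_i+\by_i\big(G_i(\tau_1)-\log(1+\tau_1)\big)+\bz_i\big(G_i(\tau_2)-\log(1+\tau_2)\big).
\end{align*}
Let $|\tau_j|\le b^{-2m}$ and $|u_i|\le r_i$. Then $|G_i(\tau_j)-\log(1+\tau_j)|\le|\tau_j|^{T_i}\le b^{-2w_i}\le r_i$. Hence $|\zeta_j(\tau)|\le\varrho$ and $|u_i+\psi_i(\tau)|\le3Kr_i$. We apply Cauchy's inequality on this polydisc. Since $b^{2m|\lambda|}\le b^{2H/m}$ and $(3K)^{|a|}\le b^{O(H/m)}$, we obtain
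\begin{equation}\label{row}
r^\beta\,\big|\text{value of the row at }P\big|\ \le\ b^{O(H/m)}\sum_{(k,a):\,F_{k,a}\ne0}b^{-|k|-(1+\eps)w\cdot a}.
\end{equation}
The right side is always at most $b^{O(H/m)}$.

Now impose on $P$ the linear conditions $F_{k,a}=0$ for $k_1,k_2<2H$ and $a\in\mathcal A$. By \eqref{count} there are at most $M/m$ of them. Every remaining term of \eqref{row} has $|k|\ge2H$ or $w\cdot a>AH$. So the right side is then at most $b^{-(1+\eps)AH+O(H/m)}$. Apply Lemma~\ref{had} to the rows multiplied by $r^\beta$, with $\vartheta=b^{-(1+\eps)AH}$. The product of the multipliers is $b^{-(1+\eps)BMH}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{upper}
$\displaystyle\frac{\log_b|\Delta(x,y,z)|}{MH}\ \le\ 1-B-(2+\eps-\kappa')g+O\Big(\frac1m\Big)$.
\end{proposition}
\begin{proof}
Divide $(x_i,y_i,z_i)$ by $b^{w_i}$. By homogeneity and \eqref{deg},
\[
|\Delta(x,y,z)|\le b^{(1-B)MH}\,|\Delta^*(e',\mathbf 1,z')|,
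\]
where $|e'_i|\le r_i$ by \eqref{good}, and $|z'_i|=b^{s_i-t_i}\le\rho^{w_i}$ with $\rho=b^{-(1-\kappa')}<1$. Consider the polynomial
\[
\varphi(\sigma)=\Delta^*\big(e',\mathbf 1,(z'_i(\sigma/\rho)^{w_i})_i\big).
\]
The substitution that defines $\Delta^*$ can only raise the exponents of $\bz$. So by Lemma~\ref{mono}, $\varphi$ vanishes at $0$ to order at least $gMH$. On $|\sigma|\le1$ it satisfies the bound of Lemma~\ref{disc}. By Schwarz's lemma, $|\varphi(\rho)|$ is at most $\rho^{gMH}$ times that bound.
\end{proof}

\section{Comparison and the end of the proof}\label{sec:end}

Put $\nu=3+\eps-(\kappa'-\kappa)$, so that $3+\frac34\eps\le\nu\le4$. Propositions~\ref{lower} and~\ref{upper} give
\[
\nu(A-B)-(1-B)\le O(1/m).
\]
The left side decreases as $B$ grows, and $B\le\theta$. Hence $\nu(A-\theta)\le1-\theta+O(1/m)$. By \eqref{par},
\[
1-\theta\le3\delta,\qquad A-\theta\ge\delta(1-\delta)^2-\frac{9\log m}m .
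\]
Since $\nu(1-\delta)^2\ge\nu-8\delta$, we conclude that
\[
\frac{\eps^2}{120}\le\delta\Big(\frac34\eps-8\delta\Big)\le O\Big(\frac{\log m}m\Big).
\]
The implied constant does not depend on $C_1$. For large $C_1$ this contradicts $m\eps^2\ge C_1\log m$. This proves Theorem~\ref{chain}, and with it Theorems~\ref{main} and~\ref{changes} and Corollary~\ref{cor}. \qed

\section{The denominators \texorpdfstring{$L_n$}{Ln}}\label{sec:lcm}

We use the following case of \cite[Theorem~2.1]{OAI}, which is also stated in \cite[Theorem~2.1]{Y1}.

\begin{theorem}[OpenAI]\label{oai}
Let $m,K\ge1$ be integers, and let $\omega,v>0$ and $0<\theta<1$ be rational, with $K\theta^m<1$ and $K(\omega/v)\theta^m<1$. Suppose that each of the rational weights $w_1,\dots,w_m$ is sufficiently large in terms of these data and of the preceding weights. Let $c_1,\dots,c_m\in\C^\times$. Then for all large and sufficiently divisible $H$ the linear forms
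\[
P\longmapsto[\tau^\lambda u^\beta]\,P\big(1+\tau,(Jc_i+u_i+\log(1+\tau))_i\big)\qquad(0\le J<K,\ \ v\lambda+w\cdot\beta/\theta<H)
\]
are linearly independent on the span of the monomials $Y^hX^\gamma$ with $\omega h+w\cdot\gamma\le H$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{lcm}]
Suppose that the theorem is false. Since $\log L_n\sim n$, there is $\nu\in(1,2)$ such that $|\pi-x_n/L_n|\le e^{-\nu n}$ for infinitely many $n$, with integers $x_n\ne0$. Let $\delta\in(0,\frac14)$ be rational, let $m$ be large, and put
\[
\theta=(1-\delta)^2,\qquad A=(1-\delta)m^{-4/m},\qquad K=\lfloor(1-\delta)^{-m}/m\rfloor,\qquad\omega=mK,\qquad v=1/\theta .
\]
Choose $w_1,\dots,w_m$ among those $n$, so large that Theorem~\ref{oai} applies, $w_i\ge m^2$, and $\log L_{w_i}\le(1+1/m)w_i$. Put $c_i=\iota x_{w_i}/L_{w_i}$, where $\iota=2\sqrt{-1}$.

The rows are now all triples $(J,\lambda,\beta)$ with $J<K$ and $\lambda+w\cdot\beta<\theta H$. As $H\to\infty$, their number is
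\[
M\sim\frac{K(\theta H)^{m+1}}{(m+1)!\prod w_i}.
\]
The mean values of $\lambda/H$ and of $w\cdot\beta/H$ tend to $\theta/(m+2)$ and $m\theta/(m+2)$. Choose $M$ columns with a nonzero determinant $\Delta$.

Replace $\log(1+\tau)$ in the coordinate $X_i$ by its Taylor polynomial $G_i$ of degree $w_i$. This changes each monomial $\tau^\lambda u^\beta$ only by terms of larger weight. So it acts on the rows by a unipotent matrix and leaves $\Delta$ unchanged. The polynomial $L_{w_i}(Jc_i+G_i)$ has Gaussian integer coefficients. With $N_i$ defined as in Section~\ref{sec:ar}, the number $\Delta\prod L_{w_i}^{N_i}$ is thus a nonzero Gaussian integer. Hence
\begin{equation}\label{l1}
\frac{\log|\Delta|}{MH}\ge-(1-\theta)-O(1/m).
\end{equation}

The substitution $\tau=e^\zeta-1$ in the original rows also acts unipotently. After it, the row $(J,\lambda,\beta)$ takes the value
\[
[\zeta^\lambda u^\beta]\,F\big(J\iota\pi+\zeta,\ (u_i+J(c_i-\iota\pi))_i\big),\qquad F(\zeta,u)=P(e^\zeta,(\zeta+u_i)_i)=\sum F_{k,a}\zeta^ku^a .
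\]
For $P$ of norm $1$, Cauchy's inequality on $|\zeta|=8eK$, $|u_i|=1$ gives $|F_{k,a}|\le e^{O(H/m)}(8eK)^{-k}$. We now estimate the row on the polydisc $|\zeta|\le K$, $|u_i|\le e^{-\nu w_i}$. There $|J\iota\pi+\zeta|\le8K$ and $|u_i+J(c_i-\iota\pi)|\le2Ke^{-\nu w_i}$. As in \eqref{row},
\[
K^\lambda e^{-\nu w\cdot\beta}\,\big|\text{value of the row at }P\big|\le e^{O(H/m)}\sum_{(k,a):\,F_{k,a}\ne0}e^{-k-\nu w\cdot a}.
\]
Impose $F_{k,a}=0$ for $k<2H$ and $w\cdot a\le AH$. The number of these conditions, divided by $M$, tends to $2(m+1)A^m/(K\theta^{m+1})=O(m^{-2})$. Lemma~\ref{had}, with $\vartheta=e^{-\nu AH}$, gives
\begin{equation}\label{l2}
\frac{\log|\Delta|}{MH}\le-\frac{\theta\log K}{m+2}-\nu(A-\theta)+O(1/m).
\end{equation}
Compare \eqref{l1} with \eqref{l2} and let $m\to\infty$. We obtain
\[
\theta\log\frac1{1-\delta}+\nu\delta(1-\delta)\le1-\theta .
\]
Dividing by $\delta$ and letting $\delta\to0$ gives $1+\nu\le2$, a contradiction.
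\end{proof}

\section{Remarks}

\subsection{The exponent \texorpdfstring{$1/3$}{1/3}}
In \eqref{eq:main}, two powers of $f$ come from the length of a chain. The third comes from the requirement that the ratios $s_i/t_i$ be close to one another. For algebraic numbers Stephan \cite{St} removes the corresponding factor and reaches the exponent $1/2$. We have not been able to do this here. Lemma~\ref{mono} controls the exponents of $\bz$ only through their sum with the weights $t_i$, so the spread $\kappa'-\kappa$ is lost in Section~\ref{sec:end}. Theorem~\ref{changes} is not affected, because there all the ratios are close to $1$.

\subsection{Effectivity}
Theorem~\ref{main} bounds the total logarithmic size of the set of $n$ with $p(n)\le fn$. This set is finite: if it contains $n$, then $p(n')\le2fn'$ for all $n'\in[n/2,n]$, and \eqref{eq:main} applies with $2f$. The proof gives no bound for its largest element. The threshold in Theorem~\ref{lcm} is not effective either.

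\begin{thebibliography}{OAI}
\bibitem[AB]{AB} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. (2) 165 (2007), 547--565.
\bibitem[BE]{BE} Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. 133 (2008), 221--250.
\bibitem[C1]{C1} G. V. Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, arXiv:2610.28079.
\bibitem[C2]{C2} G. V. Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.
\bibitem[E]{E} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.
\bibitem[Fa]{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. (2) 133 (1991), 549--576.
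\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem[LJZ]{LJZ} J. Liu, K. Jiang and P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.
\bibitem[OAI]{OAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, September 24, 2026, github.com/openai/math.
\bibitem[St]{St} R. Stephan, \emph{The Evertse--Ferretti interval result for a set of weights, and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.
\bibitem[Y1]{Y1} Y.-K. Yu, \emph{The base-$b$ irrationality exponent of $\pi$ is one}, arXiv:2612.06532.
\bibitem[Y2]{Y2} Y.-K. Yu, \emph{Ridout's theorem for $\pi$}, arXiv:2612.11441.
\end{thebibliography}
\end{document}
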